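\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\arXiv}[1]{\href{http://arxiv.org/abs/#1}{arXiv:#1}}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
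\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\rank}{rank}

\title[Wannier decay in a mobility gap]{Optimal Wannier decay in a mobility gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider lattice Hamiltonians with independent disorder whose Green function is localized at the Fermi energy. No spectral gap is assumed, and the occupied states may be extended. In every dimension, the Fermi projection has a covariant orthonormal basis of exponentially decaying Wannier functions if and only if its Chern numbers vanish. They always vanish for the Anderson model. For nonzero Chern numbers in dimensions two and three, we obtain the rates $\cO(\abs{x}^{-2})$ and $\cO(\abs{x}^{-5/2})$ in every moment, and these exponents are optimal.
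\end{abstract}

\maketitle

\section{Introduction}

For a crystal with a spectral gap, the best possible decay of Wannier functions is now known in the physical dimensions. It is exponential when the Chern numbers vanish \cite{Panati,Brouder,MPPT}. Otherwise, as Becker--Tao--Yang showed, it is Thouless's rate $\cO(\abs{x}^{-2})$ in dimension two \cite{Thouless,BTY} and $\cO(\abs{x}^{-5/2})$ in dimension three \cite{BTY2}.

Disorder can fill the gap with localized states. The material remains an insulator as long as the Fermi energy lies among them, that is, in a \emph{mobility gap}. This is the regime of the quantum Hall plateaux \cite{BES,AG}. There is then no Bloch bundle, and the Fermi projection need not satisfy any uniform exponential bound. Eigenfunctions are no substitute for Wannier functions, because localization at the Fermi energy says nothing about lower energies. We prove that the periodic picture nevertheless holds in a mobility gap, with the same obstruction and the same exponents.

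Let $\cH_n=\ell^2(\Z^d;\C^n)$. We use the maximum norm $\abs{x}$ on $\Z^d$, the balls $B(x,r)=\{y:\abs{y-x}\le r\}$, and $\ang{x}=1+\abs{x}$. If $\iota_x:\C^n\to\cH_n$ is the inclusion at $x$, the kernel of an operator is $A(x,y)=\iota_x^*A\iota_y$. Let $\omega=(\omega_x)_{x\in\Z^d}$ be independent identically distributed variables in a standard Borel space. Translation by $\gamma$, of vectors or configurations, is denoted by $\tau_\gamma$. A measurable family of operators $A=(A_\omega)$ is \emph{$\Gamma$-covariant} if
\[
 A_{\tau_\gamma\omega}=\tau_\gamma A_\omega\tau_\gamma^{-1},\qquad\gamma\in\Gamma,
\]
and \emph{covariant} if this holds for some lattice $\Gamma=M\Z^d$. We place the Fermi energy at zero.

\begin{assumption}\label{ass:A}
$H$ is a $\Z^d$-covariant self-adjoint operator on $\cH_N$. There are $h,R\ge1$ such that, for every $\omega$, $\norm{H_\omega}\le h$, the kernel $H_\omega(x,y)$ vanishes for $\abs{x-y}>R$, and it depends only on the restriction of $\omega$ to $B(y,R)$. For some $s\in(0,1)$ and $C,m>0$,
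\begin{equation}\label{eq:FM}
 \EE\norm{(H-\ii\eta)^{-1}(x,y)}^s\le Ce^{-m\abs{x-y}},\qquad 0<\abs{\eta}\le1.
\end{equation}
\end{assumption}

Condition \eqref{eq:FM} is the fractional moment bound of Aizenman--Molchanov \cite{AM}, imposed at one energy. It holds in a spectral gap and, for regular single-site distributions, at large disorder and near band edges \cite{AW}. Random hopping is allowed. So are periodic backgrounds and rational magnetic flux, after enlarging the unit cell.

The Fermi projection is $P=\one_{(-\infty,0)}(H)$. A \emph{covariant Wannier basis} for $P$ consists of a lattice $\Gamma=M\Z^d$ and random vectors $w_1,\ldots,w_n\in\cH_N$, its \emph{generators}, such that almost surely the nonzero members of the family
\[
 w_{\gamma,a}(\omega)=\tau_\gamma w_a(\tau_{-\gamma}\omega),\qquad\gamma\in\Gamma,\quad a=1,\ldots,n,
\]
form an orthonormal basis of $\Ran P_\omega$. Zero vectors are permitted because the particle density need not be rational. A generator \emph{decays exponentially} if $\EE\abs{w_a(x)}\le Ce^{-c\abs{x}}$ for some $c>0$. By Fubini's theorem this gives, almost surely,
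\[
 \abs{w_{\gamma,a}(x)}\le C_\omega\ang{\gamma}^{d+1}e^{-c\abs{x-\gamma}/2},\qquad\gamma\in\Gamma,\quad x\in\Z^d,
\]
the semi-uniform bound familiar from localized eigenfunctions \cite{DJLS}.

For an $M\Z^d$-covariant operator $A$, set
\[
 \cT(A)=M^{-d}\sum_{x\in[0,M)^d}\EE\tr A(x,x),\qquad(\partial_jA)(x,y)=\ii(x_j-y_j)A(x,y).
\]
The \emph{Chern numbers} \cite{BES,PSB} are indexed by the sets $I=\{i_1<\cdots<i_{2q}\}\subset\{1,\ldots,d\}$ with $q\ge1$:
\begin{equation}\label{eq:chern}
 c_I(P)=\frac{(2\pi\ii)^q}{q!}\sum_{\sigma\in S_{2q}}\sgn(\sigma)\,
 \cT\bigl(P\,\partial_{i_{\sigma(1)}}P\cdots\partial_{i_{\sigma(2q)}}P\bigr).
\end{equation}
They are well defined because \eqref{eq:FM} implies exponential decay of $\EE\norm{P(x,y)}$ \cite{AG}.

\begin{theorem}\label{thm:main}
Let $H$ satisfy Assumption~\ref{ass:A}.
\begin{enumerate}
\item[(i)] In every dimension $d\ge1$, $P$ has a covariant Wannier basis with exponentially decaying generators if and only if all $c_I(P)$ vanish.
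\item[(ii)] If $d\in\{2,3\}$ and some $c_I(P)\ne0$, then $P$ has a covariant Wannier basis in which $w_1,\ldots,w_{n-1}$ decay exponentially and
\begin{equation}\label{eq:rate}
 \bigl(\EE\abs{w_n(x)}^p\bigr)^{1/p}\le C_p\ang{x}^{-(d+2)/2},\qquad1\le p<\infty.
\end{equation}
In this case every covariant Wannier basis satisfies
\begin{equation}\label{eq:spread}
 \sum_a\sum_x\abs{x}^2\,\EE\abs{w_a(x)}^2=\infty.
\end{equation}
\end{enumerate}
\end{theorem}

The sum in \eqref{eq:spread} would converge if every generator obeyed \eqref{eq:rate} for $p=2$ with a larger exponent. Hence $2$ and $5/2$ cannot be improved.

\begin{corollary}\label{cor:anderson}
Let $H=-\Delta+V_\omega-E_F$ be the Anderson model on $\Z^d$, $d\ge1$, with a bounded i.i.d.\ potential. Whenever \eqref{eq:FM} holds, $P$ has a covariant Wannier basis with exponentially decaying generators. For $d\le3$, the same is true of every $H$ that satisfies Assumption~\ref{ass:A} and commutes with an on-site antiunitary operator.
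\end{corollary}

To see this, note that the reflection $x_j\mapsto-x_j$ preserves the law of the Anderson model and changes the sign of $c_I$ when $j\in I$. An on-site antiunitary changes the sign of $c_I$ when $\abs{I}=2$. The corollary applies, for instance, at weak disorder in $d\ge3$ with $E_F$ near the upper spectral edge. Then $\Ran P$ includes the energies at which absolutely continuous spectrum has long been expected; a proof is announced in \cite{OAI}.

The expectation cannot be replaced by a deterministic bound. Let $H+2\cos(\pi/\sqrt2)$ be the adjacency operator of bond percolation on $\Z$ with parameter $1/2$. On a cluster with $\ell$ sites, $H^{-1}=\cO(\ell^2)$, so \eqref{eq:FM} holds. On long clusters $P$ approaches a sine kernel. Thus $P$ has no deterministic exponential bound, and neither does any covariant Wannier basis.

We deduce Theorem~\ref{thm:main} from a comparison with a crystal. Call a covariant projection on $\cH_n$ \emph{atomic} if it is diagonal in the standard basis.

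\begin{theorem}\label{thm:structure}
Under Assumption~\ref{ass:A}, there are a deterministic periodic projection $Q$ with exponentially decaying kernel, an atomic projection $D$, and a covariant operator $W$ such that
\begin{equation}\label{eq:structure}
 WW^*=P,\qquad W^*W=Q\oplus D,\qquad\EE\norm{W(x,y)}\le Ce^{-c\abs{x-y}}.
\end{equation}
One has $c_I(Q)=c_I(P)$ for all $I$. If these numbers vanish, one can take $Q=0$.
\end{theorem}

The proof changes the disorder on a sparse set so as to open a spectral gap. It then reaches a periodic configuration through $6^d$ further changes, each supported on well separated cubes. Every change alters the Fermi projection by a local rotation and by adding and removing finitely many states per cube or cluster. Counting arguments show that the removed states can be taken from the atomic part. The rates in \eqref{eq:rate} come from applying \cite{BTY,BTY2} to $Q$.

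Independence of the disorder is essential to this argument, and the basis is covariant only under a sublattice. We do not treat continuum operators or irrational flux.

\subsection*{Related works}
Kohn \cite{Kohn} proposed that insulators are characterized by localization of the ground state, rather than by a gap. Wannier functions without periodicity were constructed in dimension one by Kivelson \cite{Kivelson} and Nenciu--Nenciu \cite{NN}, and under an additional spectral hypothesis by Lu--Stubbs--Watson \cite{LSW}. Marcelli--Moscolari--Panati \cite{MMP} and Lu--Stubbs \cite{LS} showed that a well localized basis forces the Chern marker to vanish. Ludewig--Thiang \cite{LT} and Rossi--Panati \cite{RP} expressed this obstruction through equivalence of projections, a viewpoint we also use. Weakly disordered Chern bands were studied by Becker--Oltman--Vogel \cite{BOV}. For periodic Chern bands, the rate $\abs{x}^{-2}$ was also obtained by Li--Dong--Ledwith--Khalaf \cite{LDLK}.

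The closest result is due to Bols \cite{Bols}. A projection on $\Z^2$ with a uniformly exponentially decaying kernel has an exponentially localized basis exactly when its Chern number is zero. His theorem needs no independence and is not contained in ours. Its hypothesis is supplied by a spectral gap, as in the other existence results above. The topology of mobility gaps is studied in \cite{BES,AG,PSB,Shapiro}. In that regime we know of no earlier construction of localized bases, except when all occupied states are already localized.

Several of our tools have classical sources. The resampling is a constructive form of the Lov\'asz local lemma \cite{EL}, and its color-by-color scheme follows Fischer--Ghaffari \cite{FG}. The resolvent expansion is of the type used in multiscale analysis \cite{FS}. Lemma~\ref{lem:surgery} uses the algebra of a pair of projections \cite{ASS}, and Lemma~\ref{lem:cancel} is a stable range argument in the spirit of \cite{Rieffel}.

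\section{Proof of Theorem~\ref{thm:structure}}

We may assume that $P\ne0$ with positive probability. Bases, subspaces and subsets associated with a finite set of sites are always chosen by lexicographic order and the Gram--Schmidt procedure. This makes the choices measurable and covariant.

\subsection{Equivalence of projections}
Let $\sd$ be a covariant random pseudometric on $\Z^d$ with $\sd(x,y)\le\abs{x-y}$. A covariant operator $A:\cH_n\to\cH_{n'}$ is \emph{$\sd$-local} if there are deterministic $\alpha,C>0$ such that, almost surely,
\[
 \norm{e^fAe^{-f}}\le C\quad\text{for all bounded real $f$ with }\abs{f(x)-f(y)}\le\alpha\,\sd(x,y).
\]
We say \emph{local} when $\sd$ is fixed, and \emph{uniformly local} when $\sd(x,y)=\abs{x-y}$. Sums, products and adjoints of local operators are local. Taking $f=\alpha\min(\sd(\cdot,y),\sd(x,y))$ gives
\begin{equation}\label{eq:kernel}
 \norm{A(x,y)}\le Ce^{-\alpha\sd(x,y)}.
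\end{equation}
A covariant operator with a deterministic norm bound is local if it is block diagonal with blocks of uniformly bounded $\sd$-diameter. It is also local if
\begin{equation}\label{eq:criterion}
 \norm{A(x,y)}\le Ce^{-c\abs{x-y}}\quad\text{whenever }\sd(x,y)\ne0,
\end{equation}
by Schur's test applied to $e^fAe^{-f}-A$. In particular, uniformly local operators are $\sd$-local for every $\sd$.

For local $A$, the function $z\mapsto e^{zf}Ae^{-zf}$ is holomorphic and bounded by $C$ for $\abs{\operatorname{Re}z}\le1$. Hence $\norm{e^{tf}Ae^{-tf}-A}\le2C\abs{t}$ for $\abs{t}\le1$. A Neumann series and Cauchy's formula now show that $A^{-1/2}$ is local if $A\ge c>0$. Therefore, if $E$ is a local projection, $A=AE$ and $A^*A\ge cE$, then
\[
 \pol(A)=A(A^*A+1-E)^{-1/2}
\]
is a local partial isometry with initial projection $E$.

We write $E\sim E'$ if $E=WW^*$ and $E'=W^*W$ for a local $W$. A covariant block diagonal projection, with finite blocks of uniformly bounded $\sd$-diameter, is equivalent to an atomic one. There is an absolute constant $\delta_0>0$ such that, for local projections $E,E'$ and local $T$,
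\begin{equation}\label{eq:near}
 \norm{TT^*-E}+\norm{T^*T-E'}\le\delta_0\quad\Longrightarrow\quad E\sim E'.
\end{equation}
Indeed, $T_1=ETE'$ is within $\cO(\delta_0^{1/2})$ of $T$. So $T_1^*T_1\ge E'/2$ and $T_1T_1^*\ge E/2$, and we can take $W=\pol(T_1)$.

\begin{lemma}\label{lem:rotate}
Let $E$ be a local projection. Let $v,v'$ be local partial isometries with the same initial projection and with ranges in $\Ran E$. If $\norm{v^*v'}\le1/2$, then $E-vv^*\sim E-v'v'^*$.
\end{lemma}

\begin{proof}
For $0\le t\le\pi/2$, the operator $A_t=v\cos t+v'\sin t$ satisfies $A_t^*A_t\ge v^*v/2$. The projections $E-\pol(A_t)\pol(A_t)^*$ are local and norm continuous in $t$, uniformly in $\omega$. Subdivide the interval and use \eqref{eq:near}.
\end{proof}

The next lemma compares projections that differ on separated sets. Its constants do not depend on the cardinalities of these sets.

\begin{lemma}\label{lem:surgery}
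Let $E,E'$ be local projections on $\cH_N$. Let $X_i\subset X_i^+$ be a covariant family of finite sets, where the $X_i^+$ are disjoint and the $X_i$ have uniformly bounded $\sd$-diameter. Put $\chi_i=\one_{X_i}$, $\chi_i^+=\one_{X_i^+}$ and $\chi=\sum_i\chi_i$. Suppose that
\begin{equation}\label{eq:surgery}
 \Bigl\|E-E'-\sum_i\chi_i(E-E')\chi_i\Bigr\|\le\delta,\qquad
 \Bigl\|E'\chi-\sum_i\chi_i^+E'\chi_i\Bigr\|\le\delta,
\end{equation}
where $\delta$ is below an absolute constant. Then there are local projections $F^\pm=\sum_iF_i^\pm$ with $F_i^\pm\le\chi_i$, and a local partial isometry $v$, such that
\[
 v^*v=F^-,\qquad vv^*\le E',\qquad\norm{v-F^-}\le C\delta,\qquad E\sim(E'-vv^*)\oplus F^+,
\]
with $C$ absolute. In particular, $E\oplus F^-\sim E'\oplus F^+$.
\end{lemma}

\begin{proof}
We first show that approximate identities can be checked one set at a time. Consider operators
\[
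 A=aE'+K,\qquad K=\sum_iK_i,\qquad K_i=\chi_iK_i\chi_i,\qquad a\in\{0,1\},\quad\norm{K_i}\le3,
\]
and write $A_i=aE'+K_i$. If $A,A',A''$ have this form and $a''=aa'$, then
\[
 AA'-A''=aE'K'+a'KE'+KK'-K''=\sum_i\chi_i^+(A_iA_i'-A_i'')\chi_i^++\cO(\delta)
\]
by the second bound in \eqref{eq:surgery}. That bound also gives $\norm{(1-\chi_i^+)E'\chi_i}\le\delta$, so the cutoffs change each $A_iA_i'-A_i''$ by $\cO(\delta)$. As the $X_i^+$ are disjoint,
\begin{equation}\label{eq:transfer}
 \norm{AA'-A''}=\sup_i\norm{A_iA_i'-A_i''}+\cO(\delta).
\end{equation}

Apply this with $A=A'=A''=E'+\sum_i\chi_i(E-E')\chi_i=E+\cO(\delta)$. It follows that $E'+\chi_i(E-E')\chi_i$ is within $\cO(\delta)$ of its spectral projection $E_i$ for $(1/2,\infty)$. Thus $\Delta_i=E_i-E'$ satisfies
\begin{equation}\label{eq:Delta}
 \norm{\Delta_i(1-\chi_i)}=\cO(\delta).
\end{equation}
Let $T_i$ be the partial isometry in the polar decomposition of $E_iE'$. Let $\Pi_i^-$ and $\Pi_i^+$ project onto $\Ran E'\cap\ker E_i$ and $\Ran E_i\cap\ker E'$, respectively. Then
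\[
 T_i^*T_i=E'-\Pi_i^-,\qquad T_iT_i^*=E_i-\Pi_i^+,\qquad\Pi_i^+T_i=0,\qquad E'\Pi_i^-=\Pi_i^-.
\]
The operator $\Delta_i^2$ commutes with $E_i$ and $E'$. Moreover, $E'E_iE'=E'(1-\Delta_i^2)$ and $E_iE'E_i=E_i(1-\Delta_i^2)$. With $g_i=1-(1-\Delta_i^2)^{1/2}$, this gives
\[
 T_i-E'=T_ig_i+(1-E_i)\Delta_i,\qquad T_i^*-E'=T_i^*g_i+E'\Delta_i.
\]
Since $g_i^2\le\Delta_i^2$, \eqref{eq:Delta} implies $T_i-E'=\chi_i(T_i-E')\chi_i+\cO(\delta)$. Likewise, $\Pi_i^\pm=\pm\Pi_i^\pm\Delta_i$ is within $\cO(\delta)$ of $F_i^\pm=\one_{(1/2,\infty)}(\chi_i\Pi_i^\pm\chi_i)\le\chi_i$.

The operators $F^\pm$ and $T=E'+\sum_i\chi_i(T_i-E')\chi_i$ are local. By \eqref{eq:transfer}, the identities
\[
 T^*T=E'-F^-,\qquad TT^*=E-F^+,\qquad F^+T=0,\qquad E'F^-=F^-
\]
hold up to $\cO(\delta)$. Set $v=\pol(E'F^-)=F^-+\cO(\delta)$, and apply \eqref{eq:near} to the row operator $(T,F^+):\cH_N\oplus\cH_N\to\cH_N$.
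\end{proof}

In the following two lemmas, equivalence is meant in the uniformly local sense. If $W$ is uniformly local and $\Lambda$ is a cube of side $r$, summing \eqref{eq:kernel} over pairs of sites separated by the boundary of $\Lambda$ gives
\begin{equation}\label{eq:trace}
 \tr(\one_\Lambda WW^*)=\tr(\one_\Lambda W^*W)+\cO(r^{d-1}).
\end{equation}
All errors $\cO(r^{d-1})$ are uniform in $\omega$ and in the position of $\Lambda$.

\begin{lemma}\label{lem:cancel}
Let $E,Q$ be uniformly local projections, with $Q$ deterministic. Suppose that $\tr(\one_\Lambda E)\ge\rho_1r^d-\cO(r^{d-1})$ for some $\rho_1>\cT(Q)$. If $E\oplus D\sim Q\oplus D'$ with $D,D'$ atomic, then $E\sim Q\oplus D''$ with $D''$ atomic.
\end{lemma}

\begin{proof}
Let $\rho_2=\rho_1-\cT(Q)$. Split $D$ according to the internal index and the residue class modulo a sparse lattice. We can cancel the finitely many pieces one at a time, since adding a piece to $E$ preserves the hypothesis on $E$. We may therefore assume the first of the bounds
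\begin{equation}\label{eq:densities}
 \tr(\one_\Lambda D)\le\tfrac13\rho_2r^d+\cO(r^{d-1}),\qquad
 \tr(\one_\Lambda D')\ge\rho_2r^d-\cO(r^{d-1}).
\end{equation}
The second follows from \eqref{eq:trace}.

Restricting the equivalence to $D$ gives a uniformly local $v$ with $v^*v=D$, $vv^*\le Q\oplus D'$ and $E\sim(Q\oplus D')-vv^*$. Truncate its kernel to obtain a finite range operator $v_0=v_0D$ with $\norm{v-v_0}\le1/2$. Then
\[
 \rank(\one_\Lambda v_0)\le\tfrac13\rho_2r^d+\cO(r^{d-1}).
\]
Tile $\Z^d$ by cubes whose side $r$ is a large multiple of all periods involved. By \eqref{eq:densities}, for each tile $\Lambda$ the space $\Ran(\one_\Lambda D')$ contains a subspace of dimension $\tr(\one_\Lambda D)$ orthogonal to $\Ran v_0$. This yields a block diagonal partial isometry $v'$ with $v'^*v'=D$, range in $\Ran D'$, and $v_0^*v'=0$. Lemma~\ref{lem:rotate} gives $E\sim Q\oplus(D'-v'v'^*)$. The last summand is block diagonal, hence equivalent to an atomic projection.
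\end{proof}

We also need two standard topological facts.

\begin{lemma}\label{lem:topology}
\textup{(a)} If $W$ is a covariant partial isometry with $\EE\norm{W(x,y)}\le Ce^{-c\abs{x-y}}$, then $c_I(WW^*)=c_I(W^*W)$ for all $I$.

\textup{(b)} Let $E$ be a deterministic, uniformly local, $M\Z^d$-periodic projection. Then $E\sim Q\oplus D$, where $D$ is atomic, $Q$ is a projection of the same kind as $E$, and $\cT(Q)\le dM^{-d}/2$. If all $c_I(E)$ vanish, then $E\oplus D'\sim D''$ for some atomic $D',D''$.
\end{lemma}

\begin{proof}
(a) Fix a lattice under which $W$ is covariant. By H\"older's inequality, the covariant kernels whose $L^p(\PP)$ norms decay rapidly for every $p<\infty$ form an algebra. It contains $W$ and $W^*$, since their entries are bounded by one. On this algebra $\cT$ is a trace, and the $\partial_j$ are commuting derivations with $\cT\circ\partial_j=0$. So \eqref{eq:chern} is the pairing with a cyclic cocycle, which depends only on the algebraic $K_0$ class \cite[Part~II]{Connes}.

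(b) The Bloch transform identifies deterministic uniformly local periodic operators with real analytic matrix functions on $\T^d$. A complex bundle over $\T^d$ is the sum of a trivial bundle and one of rank at most $d/2$ \cite{Husemoller}. Approximate a frame of the trivial summand by trigonometric polynomials, multiply by $E$, and take the polar part. Let $Q$ be the complement of its range in $E$.

Up to nonzero factors, the $c_I(E)$ are the integrals of the Chern character over the coordinate subtori. Since $K^0(\T^d)$ is torsion free, their vanishing makes the Bloch bundle stably trivial. Approximate a unitary stable trivialization by a trigonometric polynomial and use \eqref{eq:near}.
\end{proof}

\subsection{Resolvent estimates}
Write $G(z)=(H-z)^{-1}$ and $\mu=m/4$. For $Y:\C^N\to\cH_N$, set $Y(y)=\iota_y^*Y$ and $\norm{Y}_1=\sum_y\norm{Y(y)}$. For $r\ge R$, call $(u,r)$ \emph{good} for $\omega$ if for every $\eta\in[-1,1]$ there is $Y=\one_{B(u,r)}Y$ with
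\begin{equation}\label{eq:good}
 \norm{Y}_1\le e^{\mu r},\qquad\norm{\iota_u-(H_\omega-\ii\eta)Y}_1\le\tfrac12e^{-\mu r}.
\end{equation}
This is a closed condition on finitely many entries of $H_\omega$, and it depends only on $\omega$ in $B(u,2r)$. It involves no boundary condition, so edge states play no role.

\begin{lemma}\label{lem:good}
Almost surely $\ker H=0$, and $\PP\{(u,r)\text{ is not good}\}\le Ce^{-cr}$.
\end{lemma}

\begin{proof}
The norm $\norm{G(\ii\eta)\iota_u}$ increases as $\abs{\eta}$ decreases. By \eqref{eq:FM} and monotone convergence, its supremum $\Xi$ over $\eta\ne0$ satisfies $\EE\,\Xi^s\le C$. Finiteness of $\Xi$ for all $u$ gives $\ker H=0$.

Let $Y_\eta=\one_{B(u,r)}G(\ii\eta)\iota_u$. Then $\sup_\eta\norm{Y_\eta}_1\le(2r+1)^d\,\Xi\le e^{\mu r}$ outside an event of probability $Cr^de^{-s\mu r}$. Also,
\[
 (H-\ii\eta)Y_\eta-\iota_u=[H,\one_{B(u,r)}]G(\ii\eta)\iota_u.
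\]
The $s$th moment of the $\norm{\cdot}_1$ norm of this error is at most $Cr^de^{-mr}$. Choose a $\frac14e^{-2\mu r}$-net of $[-1,1]$ consisting of $\cO(e^{2\mu r})$ nonzero points. Outside an event of probability $Cr^de^{(3\mu-m)r}$, the error is at most $\frac14e^{-\mu r}$ at every point of the net. For any $\eta\in[-1,1]$, the operator $Y$ of the nearest net point then satisfies \eqref{eq:good}.
\end{proof}

From now on $L$ is a large integer and $b=L^2$. Until the end of Section~\ref{ss:islands}, the constants $C,c>0$ are independent of $L$. A configuration is \emph{regular} if $(u,L)$ is good for every $u\in\Z^d$.

\begin{lemma}\label{lem:decay}
\textup{(a)} Suppose that $\ker H_\omega=0$ and that for every $u$ we are given a good pair $(u,r_u)$. If no ball $B(u,4r_u)$ contains both $x$ and $y$, then
\begin{equation}\label{eq:P-decay}
 \norm{P_\omega(x,y)}\le Ce^{-c\abs{x-y}}.
\end{equation}

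\textup{(b)} If $\omega$ is regular, then $H_\omega$ is invertible, \eqref{eq:P-decay} holds for $\abs{x-y}>8L$, and
\begin{equation}\label{eq:G-regular}
 \norm{G(\ii\eta)(x,y)}\le2e^{2\mu L-\mu\abs{x-y}/2},\qquad\abs{\eta}\le1.
\end{equation}
\end{lemma}

\begin{proof}
Fix $0<\abs{\eta}\le1$. Let $Y_u$ be given by \eqref{eq:good}, and define a kernel by $K(\cdot,u)=\iota_u-(H-\ii\eta)Y_u$. This column is supported in $B(u,2r_u)$, so
\[
 \sum_z\norm{K(z,u)}e^{\mu\abs{z-u}/2}\le\tfrac12.
\]
Hence the kernel $Z=\sum_{k\ge0}K^k$ satisfies the same bound with $2$ in place of $\frac12$. Iterate the identity $G(\ii\eta)\iota_y=Y_y+\sum_uG(\ii\eta)\iota_uK(u,y)$. The remainder after $k$ steps has norm at most $2^{-k}/\abs{\eta}$, and therefore
\begin{equation}\label{eq:expansion}
 G(\ii\eta)(x,y)=\sum_{u:\,\abs{x-u}\le r_u}Y_u(x)Z(u,y).
\end{equation}
If all $r_u=L$, this gives \eqref{eq:G-regular} for $\eta\ne0$. Schur's test then bounds $\norm{G(\ii\eta)}$ uniformly in $\eta$. So $H_\omega$ is invertible and \eqref{eq:G-regular} extends to $\eta=0$.

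Under the hypothesis of (a), every term of \eqref{eq:expansion} has $\abs{u-y}>4r_u$. Thus $\norm{Y_u(x)}\le e^{\mu\abs{u-y}/4}$ and $\abs{u-y}\ge\frac45\abs{x-y}$, which gives $\norm{G(\ii\eta)(x,y)}\le2e^{-\mu\abs{x-y}/5}$. By the spectral theorem, in the strong topology,
\begin{equation}\label{eq:sign}
 1-2P=\frac2\pi\arctan H+\frac1\pi\lim_{t\downarrow0}\int_{t<\abs{\eta}<1}G(\ii\eta)\dd\eta,
\end{equation}
and the truncated integrals have norm at most $\pi$. On $[-h,h]$, the analytic function $\arctan$ is approximated within $Ce^{-ck}$ by polynomials of degree $k$. Since $H$ has finite range, the kernel of $\arctan H$ decays exponentially. This proves (a), and with it the rest of (b).
\end{proof}

\begin{lemma}\label{lem:compare}
Let $\omega$ be as in Lemma~\ref{lem:decay}\textup{(a)} and let $\omega'$ be regular. Suppose that they agree outside a union of finite sets $S_i$ at mutual distance greater than $4b$. Let $X_i$ and $X_i^+$ be the $b$- and $2b$-neighborhoods of $S_i$. If no ball $B(u,4r_u)$ meets two of the $X_i$, then $E=P_\omega$ and $E'=P_{\omega'}$ satisfy \eqref{eq:surgery} with $\delta=Ce^{-cb}$.
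\end{lemma}

\begin{proof}
The second bound in \eqref{eq:surgery} follows from \eqref{eq:P-decay} for $\omega'$ and Schur's test. In the same way, $\sum_{i\ne j}\chi_i(E-E')\chi_j=\cO(e^{-cb})$. It remains to estimate $(E-E')(1-\chi)$, for which we use \eqref{eq:sign}.

Polynomials in $H_\omega$ and $H_{\omega'}$ of degree at most $b/R-1$ agree on $\Ran(1-\chi)$. So the arctangent terms contribute $\cO(e^{-cb})$. Let $V=H_{\omega'}-H_\omega$, which is supported within distance $R$ of $\bigcup_iS_i$, and let $G'$ be the resolvent of $H_{\omega'}$. Then
\[
 G(\ii\eta)-G'(\ii\eta)=G(\ii\eta)\,VG'(0)+\ii\eta G(\ii\eta)\,VG'(0)G'(\ii\eta).
\]
By \eqref{eq:G-regular} and Schur's test, both $VG'(0)(1-\chi)$ and $VG'(0)G'(\ii\eta)(1-\chi)$ are $\cO(e^{4\mu L-cb})$. The truncated integrals of $G(\ii\eta)$ have norm at most $\pi$, and $\norm{\eta G(\ii\eta)}\le1$. Since $b=L^2$, the claim follows.
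\end{proof}

\subsection{Resampling the disorder}
Partition $\Z^d$ into \emph{blocks} $bz+[0,b)^d$, $z\in\Z^d$. The \emph{color} of a block is the class of $z$ modulo $6$. We number the colors $1,\ldots,J$, where $J=6^d$, and put $\Gamma_0=6b\Z^d$. Distinct blocks of one color are at distance greater than $5b$.

We will need a supply of occupied states in every block. Since $P\ne0$ with positive probability, there are $r_0,\kappa>0$ such that the following event has positive probability:
\begin{equation}\label{eq:well}
 \ang{\varphi_x,H\varphi_x}\le-\kappa\quad\text{for some unit vector $\varphi_x$ supported in }B(x,r_0).
\end{equation}
In each block place, in the same pattern, at least $cb^d$ disjoint balls $B(x,r_0+R)$. Call the center $x$ a \emph{well} if \eqref{eq:well} holds. These events are independent. By Hoeffding's inequality there is $\rho>0$, independent of $L$, such that a block contains at least $\rho b^d$ wells with probability at least $1-e^{-cb^d}$.

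\begin{proposition}\label{prop:resample}
For large $L$ there are a deterministic $\Gamma_0$-periodic configuration $\omega^*$, a configuration $\widetilde\omega$, and a union $S$ of blocks with the following properties.
\begin{enumerate}
\item[(a)] $\widetilde\omega$ and $S$ are measurable $\Gamma_0$-equivariant functions of $\omega$, and $\widetilde\omega=\omega$ outside $S$. Whether a block lies in $S$ depends only on $\omega$ within distance $Jb$ of it.
\item[(b)] Any $k$ given blocks all lie in $S$ with probability at most $e^{-cLk}$.
\item[(c)] Every block contains at least $\rho b^d$ wells of $\widetilde\omega$.
\item[(d)] Let $\omega^{(j)}$ equal $\omega^*$ on blocks of color at most $j$, and $\widetilde\omega$ elsewhere. Then $\omega^{(0)}=\widetilde\omega,\ \omega^{(1)},\ldots,\omega^{(J)}=\omega^*$ are all regular.
\end{enumerate}
\end{proposition}

\begin{proof}
At first let $\omega^*$ be the periodic extension of an independent copy of $\omega|_{[0,6b)^d}$. For $u\in\Z^d$ and $0\le j\le J$, consider the event that $(u,L)$ is not good for the configuration equal to $\omega^*$ on colors at most $j$ and to $\omega$ elsewhere. The restriction of this configuration to $B(u,2L)$ is i.i.d., so the event has probability at most $Ce^{-cL}$. Modulo $\Gamma_0$ there are only $(J+1)(6b)^d$ such events. By Markov's inequality we can fix $\omega^*$ so that each of them, as an event in $\omega$, has probability at most $p_0=e^{-c'L}$, where $c'>0$ is independent of $L$.

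Call these events \emph{forbidden}, together with the events that a given block has fewer than $\rho b^d$ wells. The latter also have probability at most $p_0$. A forbidden event involves only mutually adjacent blocks, hence at most one of each color. Each block is involved in at most $n_0=(J+1)(2b)^d+1$ forbidden events. Set
\[
 \varepsilon=p_0^{1/(2J)},\qquad p_i=(n_0/\varepsilon)^ip_0.
\]
For large $L$ we have $p_J=n_0^Jp_0^{1/2}<1$.

We fix $\widetilde\omega$ one color at a time and maintain the following property. After step $i$, every forbidden event has probability at most $p_i$ when the blocks of color at most $i$ are set to $\widetilde\omega$ and the others are integrated out.

Let $\beta$ be a block of color $i$. Call a configuration on $\beta$ \emph{acceptable} if inserting it leaves every forbidden event involving $\beta$ with probability at most $p_i$. By Markov's inequality, the unacceptable configurations have measure at most $n_0p_{i-1}/p_i=\varepsilon$. If $\omega|_\beta$ is acceptable, keep it. Otherwise put $\beta$ in $S$ and replace $\omega|_\beta$ by an acceptable configuration. This choice can be made measurably, because a Borel set whose nonempty sections have positive measure admits a Borel selection \cite[\S18.B]{Kechris}. We use the same rule for all blocks of color $i$. No forbidden event involves two of them, so the property is maintained.

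After step $J$ each probability is $0$ or $1$, and therefore $0$. This proves (c) and (d). Each step consults only adjacent blocks, which gives (a). Conditionally on $\omega$ on the earlier colors, the blocks of color $i$ are put in $S$ independently, each with probability at most $\varepsilon$. This gives (b).
\end{proof}

\subsection{A random metric}\label{ss:islands}
We now enclose $S$, and the places where $P$ decays slowly, in finite sets with many spare blocks. Let
\[
 \theta=\bigl(5^d+4\cdot3^dN/\rho\bigr)^{-1},\qquad C_0=J+4.
\]
For $t\in\{b,2b,4b,\ldots\}$, call $(u,t)$ \emph{exceptional} if $(u,t/L)$ is not good for $\omega$, or if $\abs{S\cap B(u,3t)}>\theta t^d$. This event depends only on $\omega$ in $B(u,C_0t)$. The ball $B(u,3t)$ meets at most $(7t/b)^d$ blocks. For large $L$, Lemma~\ref{lem:good} and Proposition~\ref{prop:resample}(b) therefore give
\begin{equation}\label{eq:exceptional}
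 \PP\{(u,t)\text{ is exceptional}\}\le Ce^{-ct/L}+2^{(7t/b)^d}e^{-cL\theta(t/b)^d}\le e^{-c_*t/L},
\end{equation}
with $c_*>0$ independent of $L$.

Let $t(u)$ be the least $t$ for which $(u,t)$ is not exceptional. It is finite almost surely. Define $\sd_\omega(x,y)$ as the least cost of a finite chain of sites from $x$ to $y$. A step from $z$ to $z'$ is free if both lie in one ball $B(u,4t(u))$ with $t(u)>b$, and otherwise costs $\abs{z-z'}$. The classes of the relation $\sd_\omega(x,y)=0$ are called \emph{islands}.

\begin{proposition}\label{prop:islands}
For large $L$ there is $\lambda=\lambda(L)>0$ such that
\begin{equation}\label{eq:metric}
 \PP\{\sd_\omega(x,y)\le\abs{x-y}/2\}\le e^{-\lambda\abs{x-y}}.
\end{equation}
Almost surely, every island $U$ is finite, contains the $8b$-neighborhood of $S\cap U$, and contains at least $\abs{S\cap U}/(\theta b^d)$ blocks.
\end{proposition}

\begin{proof}
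Suppose that $x\ne y$ are joined by a chain of cost at most $\abs{x-y}/2$. Each free step lies in a ball $B(u,8t)\subset B(u,C_0t)$ with $(u,t)$ exceptional. By the Vitali covering lemma, we can select some of these pairs so that their balls $B(u,C_0t)$ are disjoint and every free step lies in one of the tripled balls. Label each free step by such a pair. If a label is repeated, merge everything from its first to its last occurrence into one step with that label.

We are left with distinct labels $(u_1,t_1),\ldots,(u_k,t_k)$, listed in order of occurrence. Put $u_0=x$ and $\Theta=\sum_it_i$. Both $\abs{x-y}$ and $\sum_i\abs{u_i-u_{i-1}}$ are at most $\abs{x-y}/2+6C_0\Theta$. So both are at most $12C_0\Theta$, and $k\ge1$.

For a prescribed sequence of this kind, the $k$ exceptional events are independent. With $\lambda=c_*/(36C_0L)$, \eqref{eq:exceptional} bounds the probability of their intersection by
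\[
 e^{-c_*\Theta/L}\le e^{-\lambda\abs{x-y}}\prod_{i=1}^ke^{-\lambda\abs{u_i-u_{i-1}}}e^{-c_*t_i/(3L)}.
\]
The sum of the $i$th factor over $(u_i,t_i)$ is at most $CL^de^{-c_*L/3}\le1/2$. Summing over $k\ge1$ proves \eqref{eq:metric}. By the Borel--Cantelli lemma, the islands are finite.

If $u\in S\cap U$, then $B(u,3b)$ contains a block of $S$. Since $\theta<1$, we get $t(u)\ge2b$, and so $B(u,8b)\subset B(u,4t(u))\subset U$. Finally, choose points $u_j\in S\cap U$ such that the balls $B(u_j,t(u_j))$ are disjoint and their triples cover $S\cap U$. The pairs $(u_j,t(u_j))$ are not exceptional, so
\[
 \abs{S\cap U}\le\theta\sum_jt(u_j)^d\le\theta\,\Bigl|\bigcup_jB(u_j,t(u_j))\Bigr|.
\]
Every block that meets this union is contained in $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We fix $L$ so large that the preceding results apply and the finitely many smallness conditions below hold. Let $\widetilde P=P_{\widetilde\omega}$ and $P_*=P_{\omega^*}$.

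\smallskip
\noindent\emph{Step 1: from $\widetilde P$ to $P_*$.}
By Lemma~\ref{lem:decay}(b), the projections $P_{\omega^{(j)}}$ are uniformly local. The regular configurations $\omega^{(j-1)}$ and $\omega^{(j)}$ differ only on the blocks of color $j$. Lemma~\ref{lem:compare} applies with these blocks as the $S_i$ and with $r_u=L$. Using Lemma~\ref{lem:surgery} for $j=1,\ldots,J$, we find atomic projections $D_1,D_2$ such that
\begin{equation}\label{eq:step1}
 \widetilde P\oplus D_1\sim P_*\oplus D_2\quad\text{in the uniformly local sense}.
\end{equation}

\smallskip
\noindent\emph{Step 2: from $P$ to $\widetilde P$.}
Put $r_u=t(u)/L$, so that $(u,r_u)$ is good for $\omega$. The ball $B(u,4r_u)$ either has diameter $8L$ or lies in one island. By \eqref{eq:P-decay} and \eqref{eq:criterion}, $P$ is $\sd_\omega$-local.

By Proposition~\ref{prop:islands}, Lemma~\ref{lem:compare} applies to $\omega$ and $\widetilde\omega$ with the sets $S\cap U$, indexed by the islands that meet $S$. The corresponding sets $X_U$ have $\sd_\omega$-diameter zero. Lemma~\ref{lem:surgery} provides $F^\pm=\sum_UF_U^\pm\le\chi$ and $v=F^-+\cO(e^{-cb})$ such that
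\begin{equation}\label{eq:step2}
 P\sim(\widetilde P-vv^*)\oplus F^+\quad\text{in the $\sd_\omega$-local sense}.
\end{equation}

\smallskip
\noindent\emph{Step 3: exchanging the removed states for wells.}
Let $\Sigma$ be the set of wells of $\widetilde\omega$. Define $\Phi:\cH_1\to\cH_N$ by sending the basis vector at $x\in\Sigma$ to $\varphi_x$ from \eqref{eq:well}, and the other basis vectors to zero. The supports of the $\varphi_x$ are more than $R$ apart, so $\Phi^*H_{\widetilde\omega}\Phi\le-\kappa\one_\Sigma$. As $H_{\widetilde\omega}\ge-h\widetilde P$, it follows that
\begin{equation}\label{eq:gram}
 \Phi^*\widetilde P\Phi\ge(\kappa/h)\one_\Sigma.
\end{equation}

Suppose that the island $U$ contains $n_U$ blocks of $S$. Then $\rank F_U^-\le3^dNb^dn_U$. At most $5^dn_U$ blocks in $U$ are within distance $2b$ of $S$. By Proposition~\ref{prop:islands}, $U$ therefore contains at least $(\theta^{-1}-5^d)n_U$ blocks at distance greater than $2b$ from $S$. Each of them can give up at least $\rho b^d/4$ wells and still retain half of its wells. By the choice of $\theta$, we can select exactly $\rank F_U^-$ wells in this way.

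Let $\Sigma_1$ be the set of all selected wells. There is a partial isometry $\sigma$, block diagonal with respect to the islands, with $\sigma^*\sigma=F^-$ and $\sigma\sigma^*=\one_{\Sigma_1}$. By \eqref{eq:gram}, the operators
\[
 \Psi=\pol(\widetilde P\Phi\one_{\Sigma_1}),\qquad P^\flat=\widetilde P-\Psi\Psi^*
\]
are well defined and uniformly local. The selected $\varphi_x$ are supported at distance greater than $b$ from $\bigcup_UX_U$. Hence
\[
 \norm{\chi\Psi}\le(h/\kappa)^{1/2}\norm{\chi\widetilde P\Phi\one_{\Sigma_1}}\le Ce^{-cb},
\]
with constants independent of $L$. Thus $v'=\Psi\sigma$ satisfies $v'^*v'=v^*v$ and $\norm{v^*v'}\le1/2$. Lemma~\ref{lem:rotate} and \eqref{eq:step2} give
\begin{equation}\label{eq:step3}
 P\sim P^\flat\oplus D_0\quad\text{in the $\sd_\omega$-local sense},
\end{equation}
where $D_0\sim F^+$ is atomic.

\smallskip
\noindent\emph{Step 4: cancellation.}
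Apply \eqref{eq:trace} to $\Psi$ and to $\pol(\widetilde P\Phi)$, whose range lies in $\Ran\widetilde P$. This gives
\[
 \tr(\one_\Lambda P^\flat)\ge\abs{\Sigma\cap\Lambda}-\abs{\Sigma_1\cap\Lambda}-\cO(r^{d-1})\ge\tfrac12\rho r^d-\cO(r^{d-1}).
\]
By \eqref{eq:step1},
\begin{equation}\label{eq:step4}
 P^\flat\oplus\one_{\Sigma_1}\oplus D_1\sim P_*\oplus D_2\quad\text{in the uniformly local sense}.
\end{equation}
Lemma~\ref{lem:topology}(b) replaces $P_*$ by the sum of an atomic projection and a periodic $Q$ with $\cT(Q)\le d(6b)^{-d}/2<\rho/2$. Lemma~\ref{lem:cancel} then yields $P^\flat\sim Q\oplus D_3$ with $D_3$ atomic.

Together with \eqref{eq:step3}, this produces a $\sd_\omega$-local $W$ with $WW^*=P$ and $W^*W=Q\oplus D$, where $D=D_3\oplus D_0$. By \eqref{eq:kernel} and \eqref{eq:metric}, every $\sd_\omega$-local operator $W$ satisfies
\[
 \EE\norm{W(x,y)}\le Ce^{-\alpha\abs{x-y}/2}+Ce^{-\lambda\abs{x-y}}.
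\]
This proves \eqref{eq:structure}.

Atomic projections are annihilated by the $\partial_j$. So Lemma~\ref{lem:topology}(a), applied to \eqref{eq:structure}, \eqref{eq:step3} and \eqref{eq:step4}, gives $c_I(Q)=c_I(P)=c_I(P_*)$. If these numbers vanish, the last assertion of Lemma~\ref{lem:topology}(b) makes the right side of \eqref{eq:step4} equivalent to an atomic projection, after an atomic summand is added to both sides. Lemma~\ref{lem:cancel} then applies with $Q=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We use the lattice form of the periodic results.

\begin{lemma}[{\cite[Theorem~1]{BTY}, \cite[Theorem~1.2]{BTY2}}]\label{lem:periodic}
Let $d\in\{2,3\}$, and let $Q$ be a $\Gamma$-periodic projection on $\cH_N$ with exponentially decaying kernel and nonzero first Chern class. Then there are $u_1,\ldots,u_k\in\cH_N$ whose $\Gamma$-translates form an orthonormal basis of $\Ran Q$, such that $u_1,\ldots,u_{k-1}$ decay exponentially and $\abs{u_k(x)}\le C\ang{x}^{-(d+2)/2}$.
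\end{lemma}

The cited theorems concern analytic equivariant families of finite rank projections with smooth ranges in $L^2(\R^d/\Gamma)$. To apply them, choose orthonormal $g_1,\ldots,g_N\in C_c^\infty((0,1)^d)$ and embed $\cH_N$ in $L^2(\R^d)$ by $f\mapsto\sum_{x,l}f_l(x)g_l(\cdot-x)$. The Bloch fibers of the image of $Q$ form such a family, with an isomorphic Bloch bundle. Pointwise bounds pass to the coefficients $f_l(x)$.

The lower bound rests on a covariant version of the obstruction in \cite{MPPT}. It is close to the proof in \cite{BES} that localized states carry no Hall current.

\begin{lemma}\label{lem:spread}
Let $W$ be a covariant partial isometry such that $WW^*=P$ and $W^*W$ is atomic. If $\sum_x\abs{x-y}^2\,\EE\norm{W(x,y)}^2<\infty$ for every $y$, then $c_{\{j,k\}}(P)=0$ for all $j<k$.
\end{lemma}

\begin{proof}
The bounded operators covariant under the lattice of $W$ form a von Neumann algebra with finite trace $\cT$, and the hypothesis says that $\partial_jW\in L^2(\cT)$. The derivation $\partial_j$ is the generator in $L^2(\cT)$ of conjugation by $e^{\ii tx_j}$. So the Leibniz rule holds for bounded operators in its domain.

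Differentiating $W^*W$ shows that $a_j=W^*\partial_jW$ satisfies $a_j^*=-a_j$. Differentiating $PW=W$ gives $(\partial_jP)W=(1-P)\partial_jW$. Therefore
\[
 \cT(P\,\partial_jP\,\partial_kP)=\cT\bigl((\partial_jW)^*(1-P)\partial_kW\bigr)
 =\cT\bigl((\partial_jW)^*\partial_kW\bigr)+\cT(a_ja_k).
\]
The first term on the right is the average over $y$ in a period cell of
\[
 \sum_x(x_j-y_j)(x_k-y_k)\,\EE\tr\bigl(W(x,y)^*W(x,y)\bigr),
\]
which is symmetric in $j$ and $k$. The second term is symmetric because $\cT$ is a trace. Hence the antisymmetrization in \eqref{eq:chern} vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $W,Q,D$ from Theorem~\ref{thm:structure}, and a lattice $\Gamma=M\Z^d$ under which all three are covariant. Let $e$ run through the standard basis vectors over $[0,M)^d$ in the space on which $D$ acts. The random vectors $We$ decay exponentially by \eqref{eq:structure}. Their covariant translates are the vectors $W\tau_\gamma e$, and the nonzero ones form an orthonormal basis of $W\Ran D$. If all Chern numbers vanish, we take $Q=0$, and this is the basis required in (i).

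In the situation of (ii), $Q$ has nonzero first Chern class. We add the generators $Wu_1,\ldots,Wu_k$, with $u_a$ from Lemma~\ref{lem:periodic}. Their translates form an orthonormal basis of $W\Ran Q$. Since $\norm{W(x,y)}\le1$, Minkowski's inequality and \eqref{eq:structure} give
\[
 \bigl(\EE\abs{Wu_a(x)}^p\bigr)^{1/p}\le C_p\sum_ye^{-c\abs{x-y}/p}\abs{u_a(y)}.
\]
The right side decays exponentially for $a<k$ and is $\cO(\ang{x}^{-(d+2)/2})$ for $a=k$. This proves \eqref{eq:rate}.

Conversely, let $w_1,\ldots,w_n$ generate any covariant Wannier basis, with lattice $\Gamma$. Define $W:\cH_n\to\cH_N$ by sending the $a$th basis vector at $\gamma\in\Gamma$ to $w_{\gamma,a}$, and the basis vectors at other sites to zero. Then $W$ is a covariant partial isometry, $WW^*=P$, and $W^*W$ is atomic. If the generators decay exponentially, Lemma~\ref{lem:topology}(a) shows that all $c_I(P)$ vanish, which completes (i). If the sum in \eqref{eq:spread} is finite, Lemma~\ref{lem:spread} shows that all $c_{\{j,k\}}(P)$ vanish. For $d\le3$ there are no other Chern numbers, and (ii) follows.
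\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} M.~Aizenman and G.~M.~Graf, \emph{Localization bounds for an electron gas}, J. Phys. A \textbf{31} (1998), 6783--6806.

\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Random Operators}, Grad. Stud. Math. 168, Amer. Math. Soc., 2015.

\bibitem{ASS} J.~Avron, R.~Seiler and B.~Simon, \emph{The index of a pair of projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.

\bibitem{BOV} S.~Becker, I.~Oltman and M.~Vogel, \emph{Magic angle (in)stability and mobility edges in disordered Chern insulators}, \arXiv{2309.02701}.

\bibitem{BTY} S.~Becker, Z.~Tao and M.~Yang, \emph{Wannier decay and the Thouless conjecture}, \arXiv{2505.01999}.

\bibitem{BTY2} S.~Becker, Z.~Tao and M.~Yang, \emph{On optimal Wannier decay in dimension three}, \arXiv{2610.19195}.

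\bibitem{BES} J.~Bellissard, A.~van Elst and H.~Schulz-Baldes, \emph{The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. \textbf{35} (1994), 5373--5451.

\bibitem{Bols} A.~Bols, \emph{Localization dichotomy for Hall insulators on the lattice}, \arXiv{2610.08278}.

\bibitem{Brouder} C.~Brouder, G.~Panati, M.~Calandra, C.~Mourougane and N.~Marzari, \emph{Exponential localization of Wannier functions in insulators}, Phys. Rev. Lett. \textbf{98} (2007), 046402.

\bibitem{Connes} A.~Connes, \emph{Non-commutative differential geometry}, Publ. Math. IH\'ES \textbf{62} (1985), 41--144.

\bibitem{DJLS} R.~del Rio, S.~Jitomirskaya, Y.~Last and B.~Simon, \emph{Operators with singular continuous spectrum, IV}, J. Anal. Math. \textbf{69} (1996), 153--200.

\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions}, in Infinite and Finite Sets II, North-Holland, 1975, 609--627.

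\bibitem{FG} M.~Fischer and M.~Ghaffari, \emph{Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy}, Proceedings of DISC 2017.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. \textbf{88} (1983), 151--184.

\bibitem{Husemoller} D.~Husemoller, \emph{Fibre Bundles}, 3rd ed., Springer, 1994.

\bibitem{Kechris} A.~S.~Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Kivelson} S.~Kivelson, \emph{Wannier functions in one-dimensional disordered systems: application to fractionally charged solitons}, Phys. Rev. B \textbf{26} (1982), 4269--4277.

\bibitem{Kohn} W.~Kohn, \emph{Theory of the insulating state}, Phys. Rev. \textbf{133} (1964), A171--A181.

\bibitem{LDLK} Q.~Li, J.~Dong, P.~J.~Ledwith and E.~Khalaf, \emph{Constraints on real space representations of Chern bands}, \arXiv{2407.02561}.

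\bibitem{LS} J.~Lu and K.~D.~Stubbs, \emph{Algebraic localization of Wannier functions implies Chern triviality in non-periodic insulators}, Ann. Henri Poincar\'e \textbf{25} (2024), 3911--3926.

\bibitem{LSW} J.~Lu, K.~D.~Stubbs and A.~B.~Watson, \emph{Existence and computation of generalized Wannier functions for non-periodic systems in two dimensions and higher}, \arXiv{2003.06676}.

\bibitem{LT} M.~Ludewig and G.~C.~Thiang, \emph{Large-scale geometry obstructs localization}, \arXiv{2204.12895}.

\bibitem{MMP} G.~Marcelli, M.~Moscolari and G.~Panati, \emph{Localization of generalized Wannier bases implies Chern triviality in non-periodic insulators}, Ann. Henri Poincar\'e \textbf{24} (2023), 895--930.

\bibitem{MPPT} D.~Monaco, G.~Panati, A.~Pisante and S.~Teufel, \emph{Optimal decay of Wannier functions in Chern and quantum Hall insulators}, Comm. Math. Phys. \textbf{359} (2018), 61--100.

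\bibitem{NN} A.~Nenciu and G.~Nenciu, \emph{The existence of generalised Wannier functions for one-dimensional systems}, Comm. Math. Phys. \textbf{190} (1998), 541--548.

\bibitem{OAI} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Panati} G.~Panati, \emph{Triviality of Bloch and Bloch--Dirac bundles}, Ann. Henri Poincar\'e \textbf{8} (2007), 995--1011.

\bibitem{PSB} E.~Prodan and H.~Schulz-Baldes, \emph{Bulk and Boundary Invariants for Complex Topological Insulators}, Springer, 2016.

\bibitem{Rieffel} M.~A.~Rieffel, \emph{The cancellation theorem for projective modules over irrational rotation $C^*$-algebras}, Proc. London Math. Soc. \textbf{47} (1983), 285--302.

\bibitem{RP} V.~Rossi and G.~Panati, \emph{Algebraic localization of generalized Wannier bases implies Roe triviality in any dimension}, \arXiv{2407.14235}.

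\bibitem{Shapiro} J.~Shapiro, \emph{The topology of mobility-gapped insulators}, \arXiv{1811.07997}.

\bibitem{Thouless} D.~J.~Thouless, \emph{Wannier functions for magnetic sub-bands}, J. Phys. C \textbf{17} (1984), L325--L327.

\end{thebibliography}

\end{document}
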